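\documentclass[11pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\def\E{\mathbb E}

\begin{document}
\title{A 17/12 bound for TSP on half-integral instances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
We study the travelling salesman problem with arbitrary non-negative edge costs $c$. A {\em tour} of a graph is a connected spanning multigraph, made of copies of its edges, in which all degrees are even. For metric costs a tour can be shortcut to a Hamiltonian cycle. The subtour elimination LP minimizes $c(x)=\sum_e c_ex_e$ subject to
\[
x\ge 0,\qquad x(\delta(v))=2\ \ (v\in V),\qquad x(\delta(S))\ge 2\ \ (\emptyset\ne S\subsetneq V).
\]
Its integrality gap is conjectured to be $4/3$. Wolsey~\cite{W} proved the upper bound $3/2$, and this has been lowered by about $10^{-34}$~\cite{KKO22,GKL}.

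This paper is about solutions $x$ that are half-integral. Such a solution amounts to a 4-regular 4-edge-connected multigraph. It is thus the next case after the cubic 3-edge-connected graphs treated, with unit costs, by Aggarwal, Garg and Gupta~\cite{AGG}. The standard examples with gap tending to $4/3$ are half-integral, and it is conjectured that half-integral solutions determine the gap in general~\cite{SWZ,BS}.

For half-integral solutions Karlin, Klein and Oveis Gharan~\cite{KKO20} obtained the bound $1.49993$. Gupta et al.~\cite{G} improved it to about $1.498$, and Klein and Taziki~\cite{KT} to $1.49776$. The bound $4/3$ is known for unit costs~\cite{MS} and for certain supports: half-integral triangles~\cite{BC}, cycle cut instances~\cite{JKW}, and unions of closed trails of length at most four~\cite{B}. Our main result is a bound of $17/12<1.4167$ for all supports and all costs. Fix a vertex $r_0$. A {\em 1-tree} is a spanning tree on $V-r_0$ together with two edges at $r_0$.

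\begin{theorem}\label{main}
Let $x$ be a half-integral solution of the subtour LP on at least three vertices, let $c\ge0$, and let $T$ be a cheapest 1-tree in the support of $x$. The support has a tour of cost at most
\[
\min\Big\{\ \tfrac43\,c(x)+\big(c(x)-c(T)\big),\ \ \tfrac{17}{12}\,c(x)\ \Big\}.
\]
\end{theorem}

In particular the $4/3$ conjecture holds for every half-integral $x$ with $c(x)=c(T)$. This is the case in which the analysis of Christofides' algorithm gives only $3/2$, and it includes the standard examples. The theorem does not settle the conjecture for all half-integral solutions. It bounds the integrality gap; we do not claim that the construction runs in polynomial time.

Two ideas are borrowed. Deleting a random third of a 2-edge-connected subgraph, of which exactly one edge lies in each 3-edge cut, is the method of M\"omke and Svensson~\cite{MS}; see also~\cite{BC}. Reconnecting afterwards by doubled edges, and measuring this cost threshold by threshold, appear in work on the path TSP~\cite{SZ,L}. Our contribution is the construction of the subgraphs.

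\section{Preliminaries}
Graphs may have parallel edges but no loops. Let $G=(V,E)$ contain $2x_e$ copies of each edge $e$, so that $c(x)=c(E)/2$. We write $d(S)=|\delta(S)|$. In $G$ and its contractions every cut has even size, at least 4. A cut is {\em trivial} if one side is a single vertex. A graph is {\em 2-connected} if it has at least three vertices and stays connected when any one of them is deleted.

We use the following known results.

\begin{lemma}[Wolsey~\cite{W}]\label{wolsey}
The support of $x$ has a tour of cost at most $c(T)+c(x)/2$.
\end{lemma}

\begin{lemma}[Edmonds, Johnson~\cite{EJ}]\label{even}
A 2-edge-connected graph $H$ has a random edge set $F$, with all degrees even, that contains each edge with probability $2/3$. This $F$ always contains exactly two edges of every 3-edge cut of $H$.
\end{lemma}
\begin{proof}
By~\cite{EJ}, the convex hull of the complements of even subgraphs consists of the $y\in[0,1]^{E(H)}$ with $y(C\setminus W)+|W|-y(W)\ge1$ for all cuts $C$ and all $W\subseteq C$ with $|C\setminus W|$ odd. For $y\equiv1/3$ the left side is $(|C|+|W|)/3$, and $|C|+|W|$ is odd and at least 2. In a 3-edge cut $F$ has at most two edges, and two on average.
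\end{proof}

\begin{lemma}[Lempel, Even, Cederbaum~\cite{LEC}]\label{st}
The vertices of a 2-connected graph can be ordered, starting from any given vertex, so that each vertex except the first and the last has an earlier and a later neighbour.
\end{lemma}

\begin{lemma}[Menger; Perfect~\cite{P}]\label{fan}
Let $R$ be a set of vertices of a digraph and $v\notin R$. Consider directed paths from $v$ that meet $R$ exactly in their last vertex. If no vertex other than $v$ lies on all of them, then two of them have only $v$ in common. If some such path ends in $p$, one of the two can be chosen to end in $p$.
\end{lemma}

The last result is a case of directed $s$-$t$ numbering, and we include a proof. For a set $U$ in a digraph, $N(U)$ is the set of heads of the arcs leaving $U$.

\begin{lemma}[Cheriyan, Reif~\cite{CR}]\label{order}
Let a digraph have two vertices $s,t$ of out-degree 0, and let all other vertices have out-degree 2. Suppose $|N(U)|\ge2$ for every non-empty $U$ avoiding $s$ and $t$. Then there is an order, with $s$ first and $t$ last, in which every other vertex sends one arc to an earlier vertex and one to a later vertex.
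\end{lemma}
\begin{proof}
We use induction. At least two arcs enter $\{s,t\}$, so some other vertex $v$ has in-degree at most 1. Let $a,b$ be its out-neighbours. If the in-degree is 0, delete $v$, order the rest, and put $v$ between $a$ and $b$.

Otherwise let $wv$ be the arc entering $v$. Delete $v$ and add either $wa$ or $wb$. Suppose both choices violate the hypothesis, on sets $U_a$ and $U_b$. Both sets contain $w$. In the original digraph $N(U_a)$ consists of $v$ and one more vertex, and $a\in U_a\cup N(U_a)$; likewise for $b$. Put $W=U_a\cup U_b$. Since $|N(\cdot)|$ is submodular and $|N(U_a\cap U_b)|\ge2$, we have $|N(W)|\le2$. Then $N(W+v)=N(W)-v$ has at most one element, a contradiction. So we may add, say, $wa$ and order the smaller digraph. Now insert $v$ next to $a$, on the side of $b$.
\end{proof}

\section{Algorithm}
The construction has three parts. We first cut $G$ into pieces along its 4-edge cuts and show how a 2-edge-connected subgraph, chosen piece by piece, gives a tour. This tour can exceed $\frac43c(x)$ only because of clusters of cheap edges that have at least six edges leaving them. Next we build a subgraph $H_1$ that halves the excess for clusters of two vertices. Finally we build a subgraph $H_2$ that halves it for all larger clusters with exactly six edges leaving them. Averaging the two tours proves Theorem~\ref{main}.

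\paragraph{Pieces.}
A {\em hierarchy} is a laminar family of subsets of $V-r_0$ that contains $V-r_0$ and all its singletons. Let $S$ be a member that is not a singleton. Its {\em piece} is obtained from $G$ by contracting $V\setminus S$ to a vertex $r$, the {\em root}, and each maximal member properly inside $S$ to a vertex, a {\em child}. Edges at $r$ are {\em root edges} and the others are {\em inner}. Every edge of $G-r_0$ is inner in exactly one piece.

A {\em pairing} at a vertex partitions its edges into pairs, called {\em transitions}. The two edges of a transition are {\em partners}. We shall {\em keep} some edges and {\em drop} the others. Such a choice is {\em valid} at a vertex if each transition there has a kept edge. It is {\em strictly valid} if, in addition, some edge at the vertex is dropped.

A piece is {\em extendable} if, for any pairings at its children, there is a pairing at the root with the following property. Every choice on the root edges that is valid at the root extends to the inner edges, so that it is valid at every child and the kept edges form a 2-connected spanning subgraph of the piece. Replacing ``valid'' by ``strictly valid'' in both places defines {\em strictly extendable}.

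\begin{lemma}\label{glue}
Suppose all pieces of a hierarchy are extendable, or all are strictly extendable. Then the extensions combine to a 2-edge-connected spanning subgraph $H$ of $G$ with three edges at $r_0$.
\end{lemma}
\begin{proof}
Give the singletons arbitrary pairings and determine the others from the bottom up. Drop one edge at $r_0$, keep the other three, and extend from the top down. Each piece stays connected without its root, so $H[S]$ is connected for every member $S$, by induction upwards. Each piece stays connected without any one child, so $H[V\setminus S]$ is connected, by induction downwards. A kept edge lies on a cycle of kept edges in a piece, and this cycle expands to a cycle of $H$.
\end{proof}

\begin{lemma}\label{three}
A piece with three vertices, any two of which are joined by at least two edges, is extendable and strictly extendable. The extension can always be made strictly valid at both children.
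\end{lemma}
\begin{proof}
Pair any two root edges that form a transition at a child. If a child has at least two root edges whose partners are inner, pair two of these. Pair the remaining root edges arbitrarily. Each child now has a pair among its root edges, so it has a kept root edge, and no transition at a child has two dropped root edges.

If both children have a dropped root edge, keep all inner edges. Otherwise let $Y$ be a child with none and let $X$ be the other child. Either two inner edges form a transition at $X$, or two partners of inner edges at $X$ are paired at the root. So we can drop one inner edge whose partner at $X$ is kept. Keep the other inner edges.
\end{proof}

In most larger pieces the root pairing is defined by trails. Following the transitions at the children splits the edges into {\em closed trails}, which avoid the root, and {\em open trails}, which begin and end there. The {\em trail pairing} pairs the two end edges of each open trail. Given a valid choice at the root, direct each open trail so that its last arc is kept, and direct each closed trail either way. Every transition then has an entering arc and a leaving arc, and exactly $d(U)/2$ arcs leave any set $U$. A child that sends an arc to the root is a {\em port}.

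\paragraph{From a subgraph to a tour.}
Fix a maximal hierarchy of sets $S$ with $d(S)=4$, and call its pieces {\em tight}. A tight piece is 4-regular and all its 4-edge cuts are trivial. So it is either a triangle with doubled edges, to which we always apply Lemma~\ref{three}, or a simple graph.

Given $H$ as in Lemma~\ref{glue}, draw $F\subseteq H$ by Lemma~\ref{even}. In every tight piece take a cheapest set of inner edges that, together with the inner edges in $F$, connects the children. Add two copies of this set to $F$. The result is connected on $V-r_0$, and $F$ has two edges at $r_0$. So it is a tour.

Fix a tight piece and a threshold $\theta\ge0$. An inner edge is {\em heavy} if its cost exceeds $\theta$, and {\em light} otherwise. Let $E_\theta$ be the set of heavy edges. The components of the light edges form a partition $\mathcal P_\theta$ of the children into {\em parts}. Let $\kappa_\theta$ be the number of components on the children of the light edges together with the inner edges in $F$. Define
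\[
\lambda_\theta=\E\big[\,|F\cap E_\theta|+2(\kappa_\theta-1)\big]-\tfrac23|E_\theta|,
\qquad
\sigma_\theta=\tfrac12|E_\theta|-(|\mathcal P_\theta|-1).
\]
By Kruskal's algorithm the connecting set costs $\int_0^\infty(\kappa_\theta-1)\,d\theta$, and a minimum spanning tree on the children costs $\int_0^\infty(|\mathcal P_\theta|-1)\,d\theta$. These trees together span $V-r_0$. The two cheapest support edges at $r_0$ cost at most $c(\delta(r_0))/2$. Summing over tight pieces, we get
\begin{equation}\label{integrals}
\E[\text{cost of the tour}]\le\tfrac43c(x)+\sum\int_0^\infty\!\lambda_\theta\,d\theta,
\qquad
\sum\int_0^\infty\!\sigma_\theta\,d\theta\le c(x)-c(T).
\end{equation}

If $|\mathcal P_\theta|=1$ then $\lambda_\theta\le0\le\sigma_\theta$. If the piece is a doubled triangle and $|\mathcal P_\theta|=2$, then $\lambda_\theta=\sigma_\theta=0$. Indeed, either one inner edge is kept and $\E[\kappa_\theta-1]=1/3$, or both are kept, each child has degree 3 in $H$, and $\kappa_\theta=1$.

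There remains the {\em main case}, in which the piece is simple and $|\mathcal P_\theta|\ge2$. Here a part $S$ with more than one child has $d(S)\ge6$. Let $n_2$ count the parts with two children, $n_6$ the parts with at least three children and $d(S)=6$, and $n_8$ the parts with $d(S)\ge8$. The $(\sum_S d(S)-4)/2$ edges between parts are heavy, so
\begin{equation}\label{slack}
\sigma_\theta\ge\sum_{S\in\mathcal P_\theta}\Big(\frac{d(S)}4-1\Big)\ge\frac{n_2+n_6}2+n_8 .
\end{equation}

\begin{theorem}\label{two}
There are a random choice $H_1$ and a choice $H_2$ of the subgraph $H$ such that, for every piece and threshold in the main case,
\[
\lambda_\theta(H_1)\le\frac{n_2+2n_6+2n_8}3,\qquad
\lambda_\theta(H_2)\le\frac{2n_2+n_6+2n_8}3 .
\]
\end{theorem}

By \eqref{slack} the average of these two bounds is at most $\sigma_\theta$. By \eqref{integrals} some tour therefore costs at most $\frac73c(x)-c(T)$. The average of this and the bound of Lemma~\ref{wolsey} is $\frac{17}{12}c(x)$. So Theorem~\ref{main} follows from Theorem~\ref{two}, which we now prove.

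\paragraph{The first subgraph.}
We show that a simple tight piece is extendable with the trail pairing. Direct the trails as above, and let $s\ne t$ be the two ports. Let $U$ be a non-empty set of other children. If all arcs leaving $U$ had the same head, there would be only two of them. Then $d(U)=4$, and $U$ would be a single vertex with two parallel edges. So Lemma~\ref{order} applies to the children, once the arcs leaving $s$ and $t$ are ignored. (The resulting order is closely related to the good acyclic orientations of Bang-Jensen and Kriesell~\cite{BK}.)

Each child sends a {\em left arc} to an earlier vertex and a {\em right arc} to a later one, where $sr$ counts as a left arc and $tr$ as a right arc. Let $k^+(v)$, $k^-(v)$ and $\rho(v)$ count the arcs entering $v$ from later children, from earlier children and from the root. These three numbers sum to 2, and $\sum_v\rho(v)=2$.

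With probability $1/2$ we apply the following rule to the order, and otherwise to the reversed order. Keep all left arcs. Go through the children from first to last, and drop the right arc of $v$ exactly when $k^+(v)\ge1$ and both arcs entering $v$ are kept. No root edge is affected, since $k^+(t)=0$. Each child keeps both its leaving arcs or both its entering arcs, so the choice is valid. With the root placed at both ends of the order, each child has kept edges to an earlier and to a later vertex. So the kept graph is 2-connected, and Lemma~\ref{glue} gives $H_1$.

For $v\ne t$, the {\em star} of $v$ is the set of kept edges from $v$ to later children. It has one or two edges. If it has two, then $v$ has degree 3 in $H_1$, and $F$ always meets the star. Let $b(v)=1$ if the star has one edge, and $a(v)=1$ if the right arc of $v$ is dropped. Otherwise, and for $v=t$, these numbers are 0. The star has $1+k^+(v)-a(v)=2-b(v)$ edges. Writing $[\cdot]$ for an indicator, we have for every child
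\begin{equation}\label{ba}
b(v)-a(v)=1-k^+(v)-[v=t].
\end{equation}

Take a component counted by $\kappa_\theta$ that does not contain $t$. Its last vertex is the last vertex of its part, and $F$ misses the star of this vertex. For a part $S$ with last vertex $v$, let $\epsilon^+(S)$ be $b(v)$ minus the number of heavy dropped right arcs of vertices in $S$. Let $\epsilon^-(S)$ be the same quantity for the reversed order. Then
\[
\lambda_\theta(H_1)\le\tfrac13\sum_{S\in\mathcal P_\theta}\big(\epsilon^+(S)+\epsilon^-(S)\big).
\]
If the right arc of $v$ is dropped then it is heavy, so $\epsilon^+(S)\le b(v)-a(v)$. We claim that
\begin{equation}\label{eps}
\epsilon^+(S)+\epsilon^-(S)\le\min\{|S|-1,2\}+\sum_{v\in S}\rho(v)-|S\cap\{s,t\}|.
\end{equation}
For $|S|=1$ and for $|S|\ge3$ this follows from \eqref{ba} and its mirror image. Now let $S=\{u,w\}$, with the light arc directed from $u$ to $w$. By symmetry assume that $u$ comes first. We have $\epsilon^+(S)\le1-k^+(w)-[w=t]$ and $\epsilon^-(S)\le1-[u=s]$, which suffices unless $k^-(w)=2$. In that case the rule for the reversed order drops the left arc of $w$. This arc is heavy because the piece is simple, so the bound on $\epsilon^-(S)$ improves by 1.

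Summed over all parts, the last two terms of \eqref{eps} cancel. This proves the first half of Theorem~\ref{two}.

\paragraph{The second subgraph.}
In a simple tight piece, call a set $S$ of children a {\em 6-set} if $d(S)=6$ and both $S$ and its complement in the piece have at least three vertices. The parts at all thresholds form a laminar family. Take those that are 6-sets and extend them to a maximal laminar family of 6-sets. Doing this in every simple tight piece enlarges the hierarchy.

\begin{theorem}\label{strict}
Every piece of the enlarged hierarchy is strictly extendable.
\end{theorem}

We postpone the proof. Let $H_2$ be the subgraph given by Lemma~\ref{glue}. It omits an edge of $\delta(S)$ for every member $S$ of the enlarged hierarchy.

Fix a tight piece and a threshold in the main case. Contract the parts in the kept graph to obtain a 2-edge-connected graph $Q$, in which $F$ is still even. For a vertex $S$ of $Q$ let $\alpha(S)$ be the number of dropped edges in $\delta(S)$. Put $\phi(S)=1$ if $S$ has degree 3 in $Q$, and $\phi(S)=2$ otherwise. The root and the parts with one child have degree 2 or 3, so they satisfy $\phi=\alpha$.

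Order a block of $Q$ as $v_0,\dots,v_m$ by Lemma~\ref{st}, where $v_0$ is its vertex nearest to $r$. (A block with two vertices has only one such order.) Every component of $F$ in the block has a first and a last vertex. So twice the number of these components, minus 2, is at most
\[
\#\{i<m: v_i\text{ has no $F$-edge to a later vertex}\}+\#\{i>0: v_i\text{ has no $F$-edge to an earlier vertex}\}.
\]
Each event counted here has probability at most $1/3$. A vertex of degree 3 lies in only one block, and $F$ cannot miss two of its edges. So in expectation $v_i$ contributes at most $\phi(v_i)/3$ for $0<i<m$, the vertex $v_m$ contributes at most $(\phi(v_m)-1)/3$, and $v_0$ at most $1/3$.

The root lies in only one block. There it contributes exactly $q=(\phi(r)-1)/3$, the probability that it is isolated in $F$. The number of components, minus one, is additive over blocks. Deleting $r$ removes a component if $r$ is isolated. Otherwise the number is unchanged, because the two $F$-edges at $r$ lie on a cycle of $F$. Hence
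\[
2\,\E[\kappa_\theta-1]\le\tfrac13\sum_{S\in\mathcal P_\theta}\phi(S)-\tfrac13+q-2q=\tfrac13\Big(\sum_{S\in\mathcal P_\theta}\phi(S)-\phi(r)\Big).
\]
At least $(\sum_S\alpha(S)-\alpha(r))/2$ heavy edges are dropped. Therefore
\begin{equation}\label{second}
\lambda_\theta(H_2)\le\tfrac13\sum_{S\in\mathcal P_\theta,\ |S|\ge2}\big(2-\alpha(S)\big).
\end{equation}
This is the required bound if $\alpha(S)\ge1$ for each part counted by $n_6$. Suppose such a part has $\alpha(S)=0$. It is not a 6-set, so its complement consists of $r$ and one child $u$. The three edges between $u$ and $S$ are all the edges of $H_2$ at $u$. Then $\kappa_\theta=1$ and $\lambda_\theta\le0$. So the second half of Theorem~\ref{two} follows from Theorem~\ref{strict}.

\paragraph{Proof of Theorem~\ref{strict}: small pieces.}
Doubled triangles are covered by Lemma~\ref{three}. Every other piece is a contraction of a simple tight piece. Its degrees are 4 or 6, and two vertices of degree 4 are joined by at most one edge. By maximality it has the following property.
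\begin{itemize}
\item[(P)] Every non-trivial cut with at most six edges has exactly six, and one of its sides consists of two vertices of degree 4.
\end{itemize}
A piece with three vertices cannot have degrees $4,4,6$, by the definition of a 6-set, so Lemma~\ref{three} applies to it. A piece with degrees $4,4,4,6$ is a triangle whose vertices are each joined by two edges to the fourth vertex. There are two cases.
\begin{enumerate}
\item The triangle is $r,a,b$ and the fourth vertex is $h$. Pair $ra$ with $rb$, and pair the two edges $rh$. If $ra$ and $rb$ are both kept, then an edge $rh$ is dropped, and we drop $ab$. If $ra$, say, is dropped, we drop an edge $bh$ that is not the partner at $h$ of a dropped edge $rh$.
\item The root has degree 6 and the triangle is $a,b,h$. Pair any two root edges that form a transition. For the vertex $h$, take the partner of $ha$ at $a$ and the partner of $hb$ at $b$, and pair them if both are root edges. Do the same for $a$ and $b$. These pairs are disjoint, and we complete them arbitrarily. At most two children have no dropped root edge. If there are two, drop the edge between them. If there is one, drop a triangle edge at this child whose partner at the other end is kept.
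\end{enumerate}
Keep all other inner edges. In both cases the choice is strictly valid at each child, and the kept graph contains a cycle through all four vertices.

\paragraph{Proof of Theorem~\ref{strict}: the remaining pieces.}
Now let the piece have at least four vertices, and degrees other than $4,4,4,6$. Use the trail pairing, take a strictly valid choice at the root, and direct the trails. We need three consequences of (P).
\begin{itemize}
\item[(P1)] A vertex of degree 4 has no parallel edges, and no three edges are parallel.
\item[(P2)] If the root has degree 6, no three vertices of degree 4 form a triangle.
\item[(P3)] Let $U\ne\emptyset$ miss at least two vertices. However the trails are directed, $|N(U)|\ge2$.
\end{itemize}
For (P1), suppose $d(a)\le d(b)$ and at least $d(a)/2$ edges join $a$ and $b$. Then $d(b)=6$, and the cut around $\{a,b\}$ has at most six edges. So the other side consists of two vertices of degree 4. For $d(a)=4$ these are the excluded degrees. For $d(a)=6$ a vertex of degree 4 has three edges to $\{a,b\}$, and we are back in the first case. For (P2), the other side of the triangle would be the root alone, which again gives the excluded degrees. For (P3), suppose all arcs leaving $U$ enter $z$. If there are two, then $U$ is a vertex of degree 4. If there are three, then $d(z)=6$, and $U$ is one vertex of degree 6 or two of degree 4. Each case contradicts (P1).

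We grow a set $R$ of vertices. When a child joins $R$ we {\em mark} one of its transitions, and we impose the following rule.
\begin{quote}
The leaving arc of an unmarked transition is kept. The leaving arc of a marked transition is kept if and only if its entering arc is dropped.
\end{quote}
Any choice that obeys the rule is strictly valid at every child. The rule can be obeyed unless some closed trail of odd length has all its transitions marked. We must avoid this while making the kept graph 2-connected.

A closed trail is {\em idle} if it has no unmarked transition at a vertex of $R$. An idle trail may be reversed at any time. The vertices of $R$ on an idle trail are its {\em feet}. A foot lies on only one idle trail, and only once. The feet cut the trail into {\em segments}. On a trail that is not idle we can start at the root, or at an unmarked transition in $R$, and apply the rule until we leave $R$. The arcs met in this way are {\em decided}, and their status never changes. So if a trail that is not idle has a vertex outside $R$, then some decided arc leaves $R$.

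\smallskip\noindent{\em The start.}
By (P1) there are two or three ports. Call a port $p$ {\em central} if there are three ports, all of degree 4, and $p$ is adjacent to the other two along a closed trail $C^*$ of odd length. By (P2) there is at most one such $p$. If the first arc of the open trail ending in $pr$ is kept, reverse this trail. No port is then central. Indeed, the two old ports are adjacent along $C^*$ to $p$, which is no longer a port, and if the new port were central then $C^*$ would have length 4. So we can choose a dropped arc $g_0$ leaving the root which, if a central port exists, lies on its open trail.

Initially $R$ consists of the root and the ports. At each port mark a transition whose leaving arc does not enter the root; (P1) allows this. If there are three ports and one has degree 6, that port has two such transitions. We choose between them so that no idle trail has three feet.

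\smallskip\noindent{\em The steps.}
If a decided arc $g=wv$ leaves $R$, we add an {\em ear} as in case 1 or 2. Otherwise case 3 applies. All paths meet $R$ only in their last vertex, which is never the root.
\begin{enumerate}
\item The arc $g$ is dropped. By (P3) and Lemma~\ref{fan} there are two directed paths from $v$ to $R$ with only $v$ in common. The {\em ends} of the ear are their last vertices. At $v$ we mark the transition containing $g$, so all arcs leaving $v$ are kept. The other new vertices are {\em ordinary}.
\item The arc $g$ is kept. If $w\ne r$, call $w$ {\em forbidden}. If $w=r$, the forbidden vertex is the port $p^*$ defined below, if it exists. By (P3) there is a directed path from $v$ to a vertex of $R$ that is not forbidden. The ends of the ear are this vertex and $w$. All new vertices are ordinary.
\item Every trail with a vertex outside $R$ is idle. Let $K$ be a component of the piece minus $R$. Among the trails meeting $K$ choose one with the most feet, and on it an arc $uw$ from $K$ to $R$. Add $u$ to $R$ and mark a transition at $u$ that does not contain $uw$. Then $uw$ is kept, and the trail is no longer idle. We say that $u$ {\em hangs} from $w$.
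\end{enumerate}
An ear {\em turns} at an ordinary vertex if it enters and leaves by different transitions. We then mark the transition by which it enters. Otherwise it goes {\em straight}, and we mark any transition it does not use. So all arcs of an ear are kept, and their trails are not idle afterwards. A new vertex of an ear can be a foot only if the ear goes straight there.

The first step uses $g=g_0$ if the head of $g_0$ is not a port. If the head is a port, it has degree 6 by (P1), and it has an unmarked transition whose leaving arc goes to a child. We use this arc as $g$, unless it already ends at a port. In each case two ports become joined by a path of kept inner edges. If there is a third port, we call it $p^*$ and say that it hangs from $r$.

If there is a central port $p$, we restrict the first ear: one of its two paths must end at $p$ or end with an arc of $C^*$. The open trail containing $g_0$ leads to $p$ and avoids the other two ports, so Lemma~\ref{fan} provides such an ear.

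It remains to say which ear is chosen for a given $g$. Record for each path the sequence of its ordinary vertices, writing 1 for a turn and 0 otherwise. Over all directions of the idle trails and all permitted ears, make the sequence of the first path lexicographically largest. Subject to this, do the same for the second path.

\smallskip\noindent{\em Idle trails.}
Two distinct feet are {\em linked} if, for some directions of the idle trails, a directed path of their arcs joins the two feet and has no interior vertex in $R$. This relation is symmetric. Feet that are linked at some time were linked after every earlier step at which both were in $R$. Distinct consecutive feet of a trail are linked.

\begin{claim}\label{exchange}
Let $a$ be an ordinary vertex on a path $P$ of an ear, and suppose $a$ is linked to $b$ just after this ear is added. Then $b$ lies on the other path in case 1, and $b$ is the forbidden vertex in case 2.
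\end{claim}
\begin{proof}
Suppose not. If $b$ is on $P$, we may assume by symmetry that it comes after $a$. Follow $P$ to $a$, then the linking path to $b$, and then the rest of $P$ if $b$ is on it. The linking path avoids the ear, and only trails containing no arc of the ear have to be reversed. So we obtain another ear. It turns at $a$, where $P$ went straight. The restriction on the first ear still holds, because either the last arcs are unchanged or the new path enters a port along $C^*$. This contradicts the choice of the ear.
\end{proof}

\begin{claim}\label{linked}
(a) Three pairwise linked feet must be the three ports. (b) Just after case 3, the new vertex is linked to at most one foot, and an idle trail through it has at most two feet.
\end{claim}
\begin{proof}
We use induction on the steps. For (a), let $a$ be one of the three feet that was added last. By (b) it was not added in case 3. Suppose it was added with an ear. By Claim~\ref{exchange} the other two feet lie on the other path of this ear. One of them is ordinary, and Claim~\ref{exchange} fails for that vertex. So all three were in $R$ from the start.

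For (b), consider the state before the step. Call a trail meeting $K$ {\em poor} if it has at most one foot, and {\em rich} otherwise. Take as objects the poor trails and those segments of rich trails that meet $K$. Call two objects adjacent if they share a vertex of $K$. This adjacency graph is connected. Suppose two objects on different trails are adjacent, or are joined by a chain of poor trails. The trails involved can be directed independently, so all feet of the two objects are pairwise linked.

By (a), then, at most one trail is rich. If one is, a foot of a poor trail forms a linked triple with the two ends of a rich segment. So it is the unique port not on the rich trail. If no trail is rich, all feet of trails meeting $K$ are pairwise linked, so there are at most three. Thus at most one of these feet remains a foot after the step, and (b) holds, unless there are three poor trails with one foot each.

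In this last case $d(K)=6$. By (P), $K$ is one vertex of degree 6 or two vertices of degree 4. Two vertices would have seven edges on three closed trails, one of length 2, contrary to (P1). So $K$ is one vertex, the three trails have length 2, and (b) holds again.
\end{proof}

\begin{claim}\label{parity}
When $R$ contains every vertex, all idle trails have even length.
\end{claim}
\begin{proof}
Let $C$ be idle at the end. Its length is then its number of feet, and is at least 2. We follow this number through the process.

By Claim~\ref{exchange}, consecutive new feet added by one ear lie on different paths. So an ear gives a trail without feet either one foot or an even number. Suppose an ear puts $j\ge1$ feet into a segment with old ends $w,w'$. In case 2, Claim~\ref{exchange} gives $j=1$ and $w=w'$. In case 1, each of $w,w'$ is the last vertex of the path opposite to the neighbouring new foot. So $j$ is odd exactly when $w=w'$, and if $w\ne w'$ these are the two ends of an ear of case 1. By Claim~\ref{linked}(b), case 3 can only raise the number of feet to 1 or 2. Hence if the number is initially at most 2, it always stays 1 or even.

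So assume that $C$ has odd length and starts with three feet. These are the ports, and all have degree 4. Consider the three initial segments. A segment receives its first new foot only from an ear of case 1 that ends at its two ports, by arcs not on $C$. Each port has only one entering arc not on $C$. So at most one of the segments ever receives a foot, and the other two are single edges. Thus some port $p$ is central and $C=C^*$. By (P2) the third segment is not a single edge, so some ear of case 1 ends at both ports other than $p$. But the first ear ends at $p$, since $C$ stayed idle, and it uses up the only such arc at another port. This is a contradiction.
\end{proof}

Keep alternate edges on each idle trail. All other arcs are decided, so the rule is obeyed everywhere and agrees with the given choice at the root.

\smallskip\noindent{\em Connectivity.}
Suppose $u$ hangs from $w$ by case 3, applied to the component $K$. The root has no edge to $K$. Also $uw$ is the only kept edge between $w$ and $K$, since any other edge between them is its partner in the marked transition at $w$. At most one vertex hangs from any given vertex. So the vertices split into maximal chains $X=(u_0,\dots,u_j)$, $j\ge0$, in which each vertex hangs from the previous one. If $u_i$ was taken from $K$, then so were all later members of the chain, and every ear that ends at one of them has its new vertices in $K$.

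It follows that no ear has both ends in $X$. For the pair $r,p^*$ this is the reason for forbidding $p^*$. It also follows that, for $j\ge1$, the last vertex $u_j$ has a kept edge leaving $X$, since it has at least two kept edges. For $u_j=p^*$ we use (P1) instead: a port has more transitions than root edges. The first vertex $u_0$ has a kept edge leaving $X$ as well, on its ear or on the initial cycle.

Here the initial cycle consists of the root, two ports and the path joining them. It contains at most one vertex of $X$. Delete $X$ from the kept graph and follow the process. What is left of each ear is attached to earlier vertices outside $X$, and so is each hanging vertex outside $X$. Hence the kept graph without $X$ is connected. The chain $X$ is a path of kept edges, and both its ends have kept edges to the rest. So deleting any one vertex of $X$ leaves the graph connected. The kept graph is therefore 2-connected. This proves Theorem~\ref{strict}, and with it Theorems~\ref{two} and~\ref{main}. \qed

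\section{Conclusions}
Every half-integral solution of the subtour LP has a tour of cost at most $17/12$ times its own, and at most $4/3$ times its own when it costs as much as a minimum 1-tree. The second constant is best possible. Take two triangles joined by three paths of equal length, with unit costs, and put $x=1/2$ on the triangles and $x=1$ on the paths. Then $c(x)=c(T)=n$, while every tour has $4n/3-O(1)$ edges.

Inequality \eqref{second} shows what is missing for the full half-integral conjecture. It would be enough to drop two edges on the boundary of every part with more than one child, while still dropping one on each 4-edge cut of the hierarchy. We do not know whether this is always possible. It also remains to find the ears in polynomial time.

\end{document}
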